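\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\br}{Br}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\bb}{\mathbf}

\begin{document}

\title{Block fusion systems are realisable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, for every prime, that the fusion system of a block of a finite group is the fusion system of a finite group, and that the same holds for generalised block fusion systems. In particular, every exotic fusion system is block-exotic. The proof uses the classification of finite simple groups.
\end{abstract}

\maketitle

\section{Introduction}
Throughout, $p$ is a prime and $k$ is an algebraically closed field of characteristic $p$. Fusion systems are assumed to be saturated. A fusion system is \emph{realisable} if it has the form $\F_P(G)$ with $P$ a Sylow $p$-subgroup of a finite group $G$, and \emph{exotic} otherwise. A block $b$ of $kG$ determines a fusion system $\F(G,b)$ on its defect group, and a fusion system which does not arise in this way is \emph{block-exotic}. Principal blocks give all realisable systems. The following conjecture, see \cite[Part IV, 7.1]{ako}, predicts that the other blocks give nothing more.

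\begin{conj}\label{c1}
Every exotic fusion system is block-exotic.
\end{conj}

To study this problem, Kessar and Stancu \cite{ks} attached a \emph{generalised block fusion system} $\F(H,G,b)$ to a normal inclusion $G\unlhd H$ and an $H$-stable block $b$ of $kG$. Serwene \cite{s2} proposed the following strengthening.

\begin{conj}\label{c2}
Every generalised block fusion system is realisable.
\end{conj}

Conjecture \ref{c1} has been verified for particular exotic systems. These include the Solomon systems \cite{ke,cr}, the Ruiz--Viruel systems \cite{ks}, and the families treated by Serwene \cite{s1,s3} and, most recently, by Liao and Liu \cite{ll}. It has also been verified for particular blocks, for instance those of symmetric groups \cite{pu} and of general linear and unitary groups \cite{br}. Cabanes \cite[Theorem 7.11]{ca} proved it for unipotent blocks of finite reductive groups when $p\geq7$. Serwene \cite{s2} extended this to $\F(\bb N^F,\bb G^F,b)$, where $b$ is unipotent, $p\geq 7$, and $\bb N$ normalises the Levi subgroup $\bb G$ with $|\bb N^F:\bb G^F|$ prime to $p$. We prove both conjectures in full.

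\begin{theorem}\label{A}
For every finite group $G$ and every block $b$ of $kG$, the fusion system $\F(G,b)$ is realisable.
\end{theorem}

\begin{theorem}\label{B}
For all finite groups $G\unlhd H$ and every $H$-stable block $b$ of $kG$, the fusion system $\F(H,G,b)$ is realisable.
\end{theorem}

The proof has three parts. First, the realisability criterion of Broto, M\o ller, Oliver and Ruiz \cite{bmor}, as refined by Henke and Lynd \cite{hl}, reduces both theorems to a group with a single quasisimple normal subgroup. Secondly, for most groups of Lie type we use an invariant bilinear form to label Lusztig series by elements $y$ of the algebraic group itself, rather than of its dual. The fusion in a block then takes place in the centraliser of $y$. Thirdly, passing to a covering block can replace a fusion system by a subsystem of index prime to $p$, and for classical groups such subsystems can be exotic \cite{ru}. We show, using blocks with cyclic defect groups, that the exotic ones do not occur.

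Section \ref{s2} contains the background and Section \ref{s3} the reduction theorems. In Section \ref{s4} we study Brauer pairs of finite reductive groups, and in Section \ref{s5} we complete the proof.

\section{Notation and Terminology}\label{s2}
\subsection{Fusion systems}
We follow \cite{ako}, and \cite{as} for components. We write $\F_P(X)$ for the category of $X$-conjugations between subgroups of $P$, even if $P$ is not a Sylow subgroup of $X$.

\begin{theorem}\label{facts}
Let $\F$ be a fusion system on $P$.
\begin{enumerate}
\item[(a)] \cite[Theorem A]{bmor}, \cite[Theorem 1]{hl} $\F$ is realisable if and only if each component of $\F$ lies in a realisable subnormal subsystem.
\item[(b)] \cite[Proposition 4.9]{bmor}, \cite[Theorem A]{or} If the $p$-fusion system of a finite group $X$ has an exotic component, then $p\geq5$ and $X$ has a composition factor which is a classical group over some $\mathbb F_q$, with $p\nmid q(q^2-1)$ and non-abelian Sylow $p$-subgroups.
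\item[(c)] \cite{as,ch,he} Let $\E\unlhd\F$ be a system on $T$. Then $C_\F(\E)$ is normal in $\F$ and has $p$-power index in $C_\F(T)$. A component on $U$ which does not lie in $\E$ lies in $C_\F(\E)$, and then $U/(U\cap T)$ is non-abelian. The product of $O_p(\F)$ with an $\F$-invariant set of components is normal in $\F$.
\item[(d)] \cite[Corollary 6.14]{bcglo} If $Z\leq Z(\F)$, then $\F$ is realisable if and only if $\F/Z$ is.
\item[(e)] $\F$ is realisable if $p=2$ and $P$ has order at most $2^9$ \cite{aov} or sectional rank at most $4$ \cite{ol}. A block fusion system on a group of order at most $p^3$ is realisable \cite{rv,ks}.
\end{enumerate}
\end{theorem}

The classical groups in (b) have rank at least $10$, and their Sylow $p$-subgroups have order greater than $p^p$. In (c), $C_\F(\E)$ is realisable if $C_\F(T)$ is, since subsystems of $p$-power index in a realisable system are realisable.

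The subsystems of index prime to $p$ in $\F$ correspond to the subgroups of $\aut_\F(P)/\aut_{O^{p'}(\F)}(P)$, and normal subgroups give normal subsystems \cite[Part I, Theorem 7.7]{ako}. They all have the same components and the same centric subgroups. If $A$ is centric and characteristic in $P$, then inclusion and normality among these subsystems can be read off from their automisers of $A$.

\subsection{Fusion systems of blocks}
Given a maximal $b$-Brauer pair $(P,e_P)$ and $Q\leq P$, we write $(Q,e_Q)$ for the pair below it. The subgroup $Q$ is centric if and only if $Z(Q)$ is a defect group of $e_Q$. In that case $O_p(C_G(Q))\leq Q$, and $e_Q$ has a unique simple module. A centric pair $(Q,e)$ is maximal if and only if $N_G(Q,e)/QC_G(Q)$ is a $p'$-group. If $Q$ is fully centralised, its centraliser in $\F(G,b)$ is $\F(C_G(Q),e_Q)$.

We use the two Fong reductions \cite[Part IV, 6.3 and 6.6]{ako}. By the first, $\F(G,b)$ is the fusion system of a block of the stabiliser of any block covered by $b$. By the second, if $b$ covers a $G$-stable block of defect zero of $N\unlhd G$, then $\F(G,b)$ is the fusion system of a block of a central $p'$-extension of $G/N$.

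A group $X$ has \emph{characteristic $p$} if $C_X(O_p(X))\leq O_p(X)$.

\begin{lemma}\label{charp}
Let $Z\leq Z(G)$ be a $p'$-group. If $C_{G/Z}(P)$ has characteristic $p$, then $P$ is a Sylow subgroup of $G$. If $C_{G/Z}(Q)$ has characteristic $p$ for all centric $Q$, then $\F(G,b)=\F_P(G)$. Both hypotheses hold if $C_{G/Z}(z)$ has characteristic $p$ for some $z\in Z(P)$.
\end{lemma}

\begin{proof}
If $C_{G/Z}(Q)$ has characteristic $p$, then $C_G(Q)$ has only one block over each character of $Z$. This block has maximal defect and is fixed by $N_G(Q)$. The first claim follows by taking $Q=P$, and the second by Alperin's Fusion Theorem. For the last claim, every centric subgroup contains $z$, and centralisers of $p$-subgroups inherit characteristic $p$.
\end{proof}

\subsection{Generalised block fusion systems}
Let $N\unlhd H$ and let $c$ be an $H$-stable block of $kN$. A $(c,H)$-Brauer pair consists of a $p$-subgroup $Q\leq H$ and a block $e$ of $kC_N(Q)$ with $\br_Q(c)e\neq0$. The maximal such pairs are $H$-conjugate. The category $\widehat\F=\F(H,N,c)$ is defined by the conjugation action of $H$ on the pairs $(Q,e_Q)$ below a maximal one.

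Let $B$ be a block of $kH$ covering $c$, with defect group $P$ and Brauer pairs $(Q,f_Q)$. Put $\F=\F(H,B)$ and $\E=\F(N,c)$. By \cite[Theorem 3.5 and its proof]{ks} and \cite[Part IV, Theorem 6.4]{ako}, the pairs can be chosen so that $f_Q$ covers $e_Q$ for all $Q\leq P$, the system $\E$ is defined on $D=P\cap N$, and
\[\E\unlhd\widehat\F\supseteq\F .\]
In general $\E$ is not contained in $\F$.

\begin{lemma}\label{cliff}
\begin{enumerate}
\item[(a)] $O^{p'}(\aut_\E(Q))\leq\aut_\F(Q)$ for all $Q\leq D$.
\item[(b)] If $H/N$ is a $p'$-group, then $\E$ and $\F$ have index prime to $p$ in $\widehat\F$.
\item[(c)] If $C_H(D)\leq N$, or if $H/N$ is an abelian $p$-group, then $\E$ is normal in $\F$ and contains all components of $\F$.
\item[(d)] If $H/N$ is soluble, then $\E$ and $\F$ have the same components.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We follow Dade \cite{da}. Let $X=C_H(Q,e_Q)$ and let $t\in N_N(Q,e_Q)$ be a $p$-element. The algebra $(kXe_Q)^{C_N(Q)}$ is graded by $X/C_N(Q)$ and has a local identity component. Modulo its graded radical, it is therefore a twisted group algebra over $k$. Since $[t,X]\leq C_N(Q)$, the element $t$ acts on each homogeneous component of this quotient by a scalar of $p$-power order, that is, trivially. So $t$ fixes every block of $kXe_Q$, and hence fixes $f_Q$.

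(b) The three systems are defined on the same group, so this follows from (a) and $\E\unlhd\widehat\F$.

(c) Suppose $C_H(D)\leq N$. Then $f_D=e_D$, so $\aut_\E(D)\leq\aut_\F(D)$. By Alperin's Fusion Theorem and the Frattini argument, $\E$ is generated by $\aut_\E(D)$ and the groups in (a). Hence $\E\subseteq\F$. Invariance is inherited from $\widehat\F$, and the extension condition for normality is trivial as $C_P(D)\leq D$.

If $H/N$ is a $p$-group, each block of $C_N(Q)$ is covered by only one block of $C_H(Q)$, so $\F=\widehat\F$. In both cases Theorem \ref{facts}(c) gives the claim on components.

(d) Apply (b), (c) and the first Fong reduction along a chief series.
\end{proof}

By the first Fong reduction, (b) and (d) can also be used when $c$ is not stable.

\subsection{A pairing}\label{pair}
Let $(A,e)$ be a Brauer pair of a finite group $M$ such that $e$ has a unique simple module $V$. Let $t\in N_M(A,e)$, and let $\sigma\in\aut(M)$ centralise $A$ and fix $e$. Choose operators $t_V$ and $\sigma_V$ on $V$ which implement the actions of $t$ and $\sigma$ on $C_M(A)$. Since $\sigma(t)t^{-1}\in C_M(A)$, Schur's lemma gives a scalar $\zeta(t,\sigma)\in k^\times$ with
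\begin{equation}\label{zeta}
\sigma_Vt_V\sigma_V^{-1}t_V^{-1}=\zeta(t,\sigma)\,(\sigma(t)t^{-1})_V .
\end{equation}
The function $\zeta$ is multiplicative in each variable. By Clifford theory, if $M\unlhd H$, then $t$ acts on the simple $kC_H(A,e)$-modules over $V$ by tensoring with the linear character $\zeta(t,-)^{\pm1}$. If this character is trivial, then $t$ fixes every block of $C_H(A)$ covering $e$.

The next lemma is a form of the unfolding of Brauer trees studied by Feit \cite{fe}.

\begin{lemma}\label{cyclic}
Suppose that $(A,e)$ is a maximal $b$-Brauer pair and that $A/A_0$ is cyclic for some $A_0\leq A\cap Z(M)$. If $\sigma$ fixes a simple module of $b$, then $\zeta(t,\sigma)=1$ for all $t\in N_M(A,e)$.
\end{lemma}

\begin{proof}
We may replace $\sigma$ by its $p'$-part, of order $n$ say. Let $E=N_M(A,e)/C_M(A)$, and let $d$ be the order of the character $\zeta(-,\sigma)$ of $E$. In $M\rtimes\langle\sigma\rangle$, the block $e$ is covered by $n$ blocks of the centraliser of $A$, and $E$ permutes them in orbits of length $d$. So $b$ is covered by $n/d$ blocks, each with defect group $A$ and inertial index $|E|/d$.

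By Dade's theorem on cyclic defect groups, applied modulo $A_0$, the number of simple modules of each of these blocks, and of $b$, equals its inertial index. Counting the simple modules over $b$ by Clifford theory gives
\[n|E|/d^2=\sum_S n/o(S)^2 .\]
Here $S$ runs over the $|E|$ simple modules of $b$, and $o(S)$ is the length of the $\sigma$-orbit of $S$. The same formula for $\sigma^d$ shows that $\sigma^d$ fixes every $S$. Thus $o(S)\leq d$, and the formula forces $o(S)=d$ for all $S$. Hence $d=1$.
\end{proof}

\section{Reduction Theorems}\label{s3}
We first show that Theorem \ref{A} implies Theorem \ref{B}.

\begin{prop}\label{gen}
If $\F(G,b)$ is realisable, then so is $\F=\F(H,G,b)$.
\end{prop}

\begin{proof}
Let $\F$ be defined on $P$ and put $D=P\cap G$. We claim that $PG/G$ is a Sylow subgroup of $H/G$ and that $\F/D\cong\F_{PG/G}(H/G)$.

If $U/G$ is a $p$-subgroup of $H/G$, then $b$ is a block of $kU$ whose defect groups supplement $G$ in $U$. This gives the first claim. Now let $D\leq Q\leq P$ and $h\in H$ with ${}^h(QG)\leq PG$. Then ${}^h(Q,e_Q)$ is a $(b,PG)$-Brauer pair, so it lies below a $G$-conjugate of $(P,e_P)$. Hence every morphism of $\F_{PG/G}(H/G)$ lifts to $\F$, which gives the second claim.

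The pairs above $(D,e_D)$ identify $C_\F(D)$ with $\F(C_H(D,e_D),C_G(D),e_D)$, and $e_D$ has defect group $Z(D)$. Applying the claim to this system shows that $C_\F(D)/Z(D)$ is realisable. So $C_\F(D)$ is realisable by Theorem \ref{facts}(d). Since $\F(G,b)\unlhd\F$, parts (c) and (a) of that theorem finish the proof.
\end{proof}

\begin{theorem}\label{red}
Suppose that Theorem \ref{A} fails. Choose a block $B$ of a group $H$ such that $\F=\F(H,B)$ is exotic and $|H:O_{p'}(Z(H))|$ is minimal. Then $H$ has a quasisimple normal subgroup $N$ such that $C_H(N)=Z(H)$ is a $p'$-group. The block $c$ of $kN$ covered by $B$ is $H$-stable, and $\E=\F(N,c)$ has an exotic component. Moreover:
\begin{enumerate}
\item[(a)] If $p\leq3$, we may choose $H=N$.
\item[(b)] If $p\geq5$, then $H/N$ is a $p'$-group, unless $N/Z(N)\cong\mathrm{PSL}_n(\varepsilon q)$ with $\varepsilon=\pm1$ and $p\mid q-\varepsilon$.
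\item[(c)] No proper subgroup of $H$ contains $N_H(Q,f_Q)$ for all centric $Q$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $P$ be the defect group and $Z=O_{p'}(Z(H))$. By minimality, all blocks of proper subgroups containing $Z$ have realisable fusion systems. By the Fong reductions, all blocks covered by $B$ are stable, and every normal subgroup meeting $P$ trivially lies in $Z$. Factoring out $O_p(Z(H))$ and using Theorem \ref{facts}(d) gives $Z(H)=Z$.

\emph{Step 1: $O_p(\F)=1$, and $\F$ permutes its components transitively.} Some component $\mathcal C$ lies in no realisable subnormal subsystem. Let $\mathcal N\unlhd\F$ be the product of $O_p(\F)$ and the components not conjugate to $\mathcal C$, and let it be defined on $U$. If $U\neq1$, then $C_H(U)<H$, so $C_\F(U)$ is realisable. Then $C_\F(\mathcal N)$ is a realisable normal subsystem containing $\mathcal C$, a contradiction. So $U=1$.

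\emph{Step 2: $H=KC_H(P\cap K)$ for each $K\unlhd H$, and $H$ has no normal subgroup of index $p$.} The group $K_1=KC_H(P\cap K)$ is normal by the Frattini argument, and it contains $C_H(P\cap K_1)$. If $K_1<H$, then $\F$ is realisable by Lemma \ref{cliff}(c) and minimality. The same lemma excludes a normal subgroup of index $p$.

\emph{Step 3: the subgroup $N$.} We have $O_p(H)=1$ and $O_{p'}(H)=Z$. So $F^*(H)=ZN_1\cdots N_m$, where the $N_i$ are quasisimple and $P\cap N_i\neq1$. The group $C_H(P\cap F^*(H))$ therefore normalises each $N_i$, and Step 2 gives $N_i\unlhd H$. By the Schreier property, $H/F^*(H)$ is soluble. By Lemma \ref{cliff}(d), the components of $\F$ are those of the systems $\E_i=\F(N_i,c_i)$, where $c_i$ is covered by $B$.

The group $O_p(\E_i)$ is normal in $\F(H,N_i,c_i)$, hence in $\F$, so it is trivial. Thus each $\E_i$ has a component. As $P\cap N_i$ is strongly closed, Step 1 gives $m=1$. Put $N=N_1$. Then $\E$ and $\F$ have the same components, and one of them is exotic by Theorem \ref{facts}(a).

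\emph{Step 4: the remaining claims.} If $p\leq3$, then $\E$ is exotic by Theorem \ref{facts}(b), which gives (a). Outside the exception in (b), the group $\mathrm{Out}(N)$ has a normal $p$-complement, so (b) follows from Step 2.

Suppose that $H_1$ contains all the groups in (c). Then the centric pairs $(Q,f_Q)$ are Brauer pairs of $H_1$, with the same inclusions and normalisers, and $(P,f_P)$ is maximal. By Alperin's Fusion Theorem, the corresponding block of $H_1$ has fusion system $\F$. Hence $H_1=H$.
\end{proof}

The next lemma adapts an argument familiar from the blocks of symmetric and classical groups \cite{pu,br,fs}.

\begin{lemma}\label{fix}
In Theorem \ref{red}, let $p$ be odd and choose $H=N$ if $p=3$. Suppose that $N/Z(N)$ is alternating, with natural set $V$, or classical in characteristic different from $p$, with natural module $V$. Exclude $\mathrm{PSL}_n(\varepsilon q)$ with $p\mid q-\varepsilon$. Then no centric subgroup fixes a point, respectively a non-zero vector, of $V$.
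\end{lemma}

\begin{proof}
We have $P\leq N$, and $P$ is non-abelian. So $H$ induces no exceptional automorphism of $A_6$, $B_2$ or $D_4$.

Let $Q\unlhd R$ be centric. Write $V$ as the union, respectively the sum, of its fixed part $V_0(Q)$ and the canonical complement. Let $R_0$ act as $R$ on $V_0(Q)$ and trivially on the complement. By our hypotheses on $p$, we may view $R_0$ as a $p$-subgroup of $N$.

The group $Z(R_0)$ is central in $C_N(R)$, so it lies in $R$. It centralises $Q$, so it lies in $Q$, and therefore it acts trivially on $V_0(Q)$. Thus $R_0=1$. It follows that $V_0(Q)=V_0(P)$ for all centric $Q$.

Let $N_1$ be the stabiliser in $N$ of the decomposition given by $P$. Then $N_H(N_1)$ contains $N_H(Q)$ for all centric $Q$. If $V_0(P)$ is non-trivial, then $N_1$ is not normal in $N$, contradicting Theorem \ref{red}(c).
\end{proof}

\section{Brauer pairs of finite reductive groups}\label{s4}
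\subsection{Background}
Let $q$ be a power of a prime $r\neq p$. Let $\bb G$ be a connected reductive group with Frobenius map $F$ over $\mathbb F_q$, and put $G=\bb G^F$. See \cite{ce,gm} for the character theory. For a torus $\bb T$ with cocharacter lattice $\Lambda(\bb T)$, we identify $\bb T$ with $\Lambda(\bb T)\otimes(\mathbb Q/\mathbb Z)_{r'}$. If $\bb T$ is $F$-stable, we identify $\bb T^F$ with $\Lambda(\bb T)/(F-1)\Lambda(\bb T)$. These identifications are natural in $\bb T$.

Let $x$ be an automorphism of $p$-power order of a connected reductive group $\bb C$. The following facts go back to Steinberg, see \cite{dm}. The group $\bb C_1=C^\circ_{\bb C}(x)$ is reductive and has $p$-power index in $C_{\bb C}(x)$. If $\bb S$ is a maximal torus of $\bb C_1$, then $\bb S^+=C_{\bb C}(\bb S)$ is a maximal torus of $\bb C$, and $\Lambda(\bb S)=\Lambda(\bb S^+)^x$. The coroots of $\bb C_1$ are sums over $x$-orbits of coroots, possibly doubled if $p=2$.

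For a $p$-subgroup $Q\leq G$ we put $\bb C_Q=C^\circ_{\bb G}(Q)$. By induction, $\bb C_Q$ is reductive and has $p$-power index in $C_{\bb G}(Q)$.

Let $p$ be odd. Let $\bb J$ be a simple factor of an $F$-stable connected reductive group, and let $F^m$ be the least power of $F$ stabilising it. We call $\bb J$ \emph{linear} if $\bb J_{\rm ad}^{F^m}\cong\mathrm{PGL}_n(\varepsilon q^m)$ with $p\mid q^m-\varepsilon$. These are the factors of type $\bb a$ of Cabanes and Enguehard \cite[Definition 22.4]{ce}. The property that all simple factors are linear passes to $F$-stable Levi subgroups, and to connected centralisers of $p$-groups of algebraic automorphisms commuting with $F$.

\subsection{Self-dual groups}
We call $\bb G$ \emph{self-dual} if $[\bb G,\bb G]$ is simply connected and the cocharacter lattice carries a Weyl-invariant symmetric form $\beta$ which is perfect over $\mathbb Z[1/pr]$ and satisfies $\beta(F\mu,F\nu)=q^2\beta(\mu,\nu)$. By conjugation and restriction, $\beta$ is then defined for every subtorus. A connected reductive subgroup is \emph{balanced} if $\beta(\alpha^\vee,\alpha^\vee)/2$ is a power of $p$ for each of its coroots $\alpha^\vee$.

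We use three kinds of example. In each, $\bb G_0=[\bb G,\bb G]$ is simple.
\begin{enumerate}
\item[(I)] $\bb G_0$ is simply laced and $\bb G=(\bb G_0\times\bb T_0)/Z(\bb G_0)$, where $\bb T_0$ is a maximally split torus of $\bb G_0$. Let $\Lambda_0$ be the coroot lattice, with coroots of norm $2$. Away from $r$, the cocharacter lattice of $\bb G$ is $\{(u,v)\in\Lambda_0^*\oplus\Lambda_0^*\mid u+v\in\Lambda_0\}$. The form $u\cdot u'-v\cdot v'$ is unimodular on it. Here $Z(\bb G)$ is connected, and the field and graph automorphisms of $\bb G_0$ extend to $\bb G$.
\item[(II)] $p=2$ and $\bb G=\bb G_0$ has type $B_n$, $C_n$ or $F_4$. The short coroots have norm $2$.
\item[(III)] $p$ is odd and $\bb G=\mathrm{Sp}(V)$, with the standard form on $\mathbb Z^n$.
\end{enumerate}
By the description of coroots above, every $\bb C_Q$ is balanced in cases (I) and (II). In case (III), $\bb C_Q$ is balanced when $C_V(Q)=0$: it is then a product of general linear groups, each acting on $V$ with $p$-power multiplicity.

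For the rest of this section, except in Lemma \ref{inner}, $\bb G$ is self-dual. Let
\[\Omega=\{y\in\bb G\mid y\text{ is a semisimple $p'$-element and }F(y)=y^{q^2}\}.\]
For $y\in\Omega$, the group $C_{\bb G}(y)$ is connected and $F$-stable.

Let $\bb T$ be an $F$-stable maximal torus of $\bb C_Q$. Averaging over an automorphism of $p$-power order is an orthogonal projection defined over $\mathbb Z[1/p]$. So, by induction on $|Q|$, the form $\beta$ is perfect on $\Lambda(\bb T)$ over $\mathbb Z[1/pr]$. Hence $y\mapsto\beta(y,-)$ identifies the $p'$-elements of $\bb T$ with the characters of $\Lambda(\bb T)$ of order prime to $pr$. Since $\beta(Fy,F\nu)=q^2\beta(y,\nu)$, the character $\beta(y,-)$ is $F$-invariant exactly when $y\in\Omega$. We obtain a bijection
\[y\longmapsto\theta_y\]
from $\Omega\cap\bb T$ to the set of characters of $\bb T^F$ of order prime to $p$.

For $y\in\Omega\cap\bb C_Q$, choose such a torus $\bb T$ containing $y$. Let $\gamma_Q(y)$ be the sum of the blocks of $k\bb C_Q^F$ which meet the geometric Lusztig series of $(\bb T,\theta_y)$.

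\begin{lemma}\label{series}
Let $y\in\Omega\cap\bb C_Q$.
\begin{enumerate}
\item[(a)] $C_{\bb C_Q}(y)$ is connected. The idempotents $\gamma_Q(y)$, with $y$ taken up to $\bb C_Q^F$-conjugacy, are orthogonal and have sum $1$.
\item[(b)] If $Q\unlhd R$, $R/Q$ is a cyclic $p$-group and $R\leq C_G(y)$, then $\br_R(\gamma_Q(y))\gamma_R(y)=\gamma_R(y)$.
\item[(c)] If $\bb C_Q$ is balanced, the geometric series of $(\bb T,\theta_y)$ is a single rational series. Its label has connected centraliser in the dual group, and this centraliser is dual to $C_{\bb C_Q}(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The component group of $C_{\bb C_Q}(y)$ is a $p'$-group, because $y$ is a $p'$-element. It is also a $p$-group, because it embeds in the component group of the centraliser of $Q$ in the connected group $C_{\bb G}(y)$. So it is trivial.

Two pairs $(\bb T,\theta_y)$ and $(\bb T',\theta_{y'})$ are geometrically conjugate exactly when $y$ and $y'$ are conjugate in $\bb C_Q$. By Lang's theorem, they are then conjugate under $\bb C_Q^F$. Finally, each block meets exactly one series labelled by a $p'$-element, by the theorem of Brou\'e--Michel and Hiss \cite[Theorem 9.12]{ce}.

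(b) Write $R=Q\langle x\rangle$. We apply \cite[Theorem 4.14]{bdr} to $\bb C_Q\langle x\rangle$. It says that the Brauer map sends the idempotent of an $x$-stable union $\mathcal X$ of $p'$-series of $\bb C_Q^F$ to the sum of the idempotents of the series of those pairs $(\bb S,\eta)$ of $\bb C_R$ for which $(\bb S^+,\eta^+)\in\mathcal X$. Here $\eta^+$ is the unique $x$-stable extension of $\eta$ of $p'$-order.

For $y\in\Omega\cap\bb S$, the character $\theta_y$ of $(\bb S^+)^F$ is $x$-stable and restricts to the character $\theta_y$ of $\bb S^F$. So $(\bb S,\theta_y)$ is sent to $(\bb S^+,\theta_y)$, and (b) follows.

(c) We have $\beta(y,\alpha^\vee)=\frac12\beta(\alpha^\vee,\alpha^\vee)\,\alpha(y)$. So $\theta_y$ vanishes on $\alpha^\vee$ exactly when $\alpha$ is a root of $C_{\bb C_Q}(y)$. By (a), the reflections in these roots generate the stabiliser of $y$, and so of $\theta_y$, in the Weyl group.
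\end{proof}

Fix a block $b$ of $kG$ with maximal Brauer pair $(P,e_P)$, and put $\F=\F(G,b)$. Choose $y$ with $e_P\gamma_P(y)\neq0$. For $Q\leq P$, set
\[\bb Y=C_{\bb G}(y),\qquad \bb Y_Q=C^\circ_{\bb Y}(Q)=C_{\bb C_Q}(y),\qquad \bb K_Q=[\bb Y_Q,\bb Y_Q].\]

\begin{prop}\label{sub}
For all $Q\leq P$, we have $e_Q\gamma_Q(y)\neq0$ and $N_G(Q,e_Q)\leq C_G(Q)N_{\bb Y^F}(Q)$. In particular, $\F\subseteq\F_P(\bb Y^F)$.
\end{prop}

\begin{proof}
Let $Q\unlhd R\leq P$ with $R/Q$ cyclic. By Lemma \ref{series}(b),
\[\br_R(e_Q\gamma_Q(y))\,e_R\gamma_R(y)=e_R\gamma_R(y).\]
The first claim follows by downward induction. The blocks of $\bb C_Q^F$ covered by $e_Q$ are conjugate under $C_G(Q)$. So the elements $y'$ with $e_Q\gamma_Q(y')\neq0$ form a single $C_G(Q)$-class, and the Frattini argument gives the rest.
\end{proof}

Let $e_Q^\circ$ denote a block of $\bb C_Q^F$ which is covered by $e_Q$ and is a summand of $\gamma_Q(y)$. Since the index is a power of $p$, the block $e_Q$ is the only block of $C_G(Q)$ covering $e_Q^\circ$.

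\begin{lemma}\label{centric}
Let $Q$ be centric and $\bb C_Q$ balanced.
\begin{enumerate}
\item[(a)] $Z(\bb Y_Q)^F_p\leq Q$. The canonical character $\chi_Q$ of $e_Q^\circ$ corresponds under Jordan decomposition to a unipotent character $\psi_Q$ of $\bb Y_Q^F$ of central defect.
\item[(b)] If $p=2$, every simple factor of $\bb K_Q$ has type $G_2$, $F_4$ or $E_n$.
\item[(c)] If $p$ is odd, no simple factor of $\bb K_Q$ is linear, and $Z((\bb K_Q)_{\rm sc})^F$ is a $p'$-group.
\end{enumerate}
\end{lemma}

\begin{proof}
The block $e_Q^\circ$ has the central defect group $Z_0=Z(Q)\cap\bb C_Q$. It contains a character in the series of $(\bb T,\theta_y)$. This character is trivial on $Z_0$, so it is $\chi_Q$. By Lemma \ref{series}(c), it corresponds to a unipotent character $\psi_Q$ of $\bb Y_Q^F$ with $|\bb Y_Q^F|_p/\psi_Q(1)_p=|Z_0|$. Now $Z_0\leq Z(\bb Y_Q)^F$, and $\psi_Q(1)$ divides $|\bb Y_Q^F:Z(\bb Y_Q)^F|$. This gives (a).

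It follows that each factor of $(\bb K_Q)_{\rm sc}^F$ has a unipotent character of central defect. This is impossible for a linear factor, and for types $A$ to $D$ when $p=2$, since all unipotent characters then lie in the principal block \cite{ce,en}. It is also impossible for type $E_6$ when $p=3$ and the centre has a non-trivial $F$-fixed point \cite{en}. For odd $p$, this is the only non-linear type in which $p$ divides the order of the finite centre.
\end{proof}

\begin{theorem}\label{principal}
In each of the following cases, $P$ is a Sylow subgroup of $\bb Y^F$ and $\F=\F_P(\bb Y^F)$.
\begin{enumerate}
\item[(a)] $p=2$, $\bb G$ is as in (I) or (II), and $\bb K_P=1$.
\item[(b)] $p$ is odd, and for every centric $Q$ the group $\bb C_Q$ is balanced and has only linear factors.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that $\bb C_Q$ is balanced and $\bb K_Q=1$. Then the series of $(\bb T,\theta_y)$ consists of one character. So $e_Q^\circ=\gamma_Q(y)$, and $N_{\bb Y^F}(Q)$ fixes $e_Q$. In case (b), this applies to all centric $Q$, by Lemma \ref{centric}(c). In both cases it applies to $P$.

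If $x\in N_{\bb Y^F}(P)$ is a $p$-element, Lemma \ref{series}(b) now gives $\br_{P\langle x\rangle}(e_P)\neq0$. By maximality, $x\in P$. So $P$ is a Sylow subgroup of $\bb Y^F$.

Let $Q$ be centric in $\F_P(\bb Y^F)$. Then $Q$ is also $\F$-centric. In case (a), $\bb Y_Q^F$ has a central Sylow $2$-subgroup, so $\bb K_Q=1$. Thus $N_{\bb Y^F}(Q)$ fixes $e_Q$ in both cases. Alperin's Fusion Theorem and Proposition \ref{sub} finish the proof.
\end{proof}

\subsection{The primes $2$ and $3$}

\begin{prop}\label{two}
If $p=2$ and $\bb G$ is as in (I) or (II), then $\F$ is realisable.
\end{prop}

\begin{proof}
By Theorem \ref{principal} and Lemma \ref{centric}(b), we may assume that $\bb K_P$ has a factor of exceptional type. This factor is obtained from $\bb G$ by repeatedly taking connected centralisers of semisimple elements and of involutory automorphisms. These operations never produce type $G_2$, and they produce a proper subgroup of type $F_4$ only inside $E_6$.

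So either $\bb G=\bb K_P$ has type $F_4$ and $P=1$, or $\bb G_0$ has type $E_n$ and $P$ centralises a subgroup $F_4<E_6$. The centraliser of this subgroup in the adjoint group is $1$, $A_1$ or $G_2$ for $n=6,7,8$ respectively \cite{ls}. Finite $2$-subgroups of these groups have sectional rank at most $4$. Now apply Theorem \ref{facts}(d),(e) to $P/(P\cap Z(\bb G))$.
\end{proof}

The next lemma extends to bad primes an idea of Cabanes and Enguehard: the non-linear part of the centraliser of a centric subgroup does not depend on the subgroup, see \cite[Theorem 7.11]{ca}.

\begin{lemma}\label{inner}
Let $p$ be odd and let $\bb X$ be connected reductive with Frobenius map $F$. Let $Q\unlhd R$ be $p$-subgroups of $\bb X^F$, and let $\bb J$ be a non-linear simple factor of $C^\circ_{\bb X}(Q)$. Then $R$ normalises $\bb J$, and one of the following holds.
\begin{enumerate}
\item[(i)] $R$ acts on $\bb J$ by inner automorphisms.
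\item[(ii)] $p=3$, $\bb J$ has type $D_4$, and $Z(\bb J)\leq Z^\circ(C^\circ_{\bb X}(Q))$.
\end{enumerate}
In case (i), let $\widetilde{\bb J}$ be the product of the $F$-conjugates of $\bb J$. Suppose that $Z(\widetilde{\bb J}_{\rm sc})^F$ is a $p'$-group, that $|R:Q|=p$, that $C_R(Q)\leq Q$, and that $Z(C^\circ_{\bb X}(R))^F_p\leq R$. Then $R$ centralises $\bb J$.
\end{lemma}

\begin{proof}
We prove the first assertion by induction on $\dim\bb X$, for $R\leq\bb X_{\rm ad}^F$ acting on $\bb X$. Passing to a factor and to a power of $F$, we may assume that $\bb X$ is simple. It is non-linear because $\bb J$ is. We may also assume that $Q\neq1$.

Take $z\in Q\cap Z(R)$ of order $p$ and put $\bb X_1=C^\circ_{\bb X}(z)$. If $R\leq C^\circ_{\bb X_{\rm ad}}(z)$, then induction applies to $\bb X_1$. The component group of $C_{\bb X_{\rm ad}}(z)$ embeds $F$-equivariantly in $Z(\bb X_{\rm sc})$. So in the remaining case $p=3$, $\bb X$ has type $E_6$, $F$ acts trivially on $Z(\bb X_{\rm sc})$, and $\bb X_1$ has type $A_2^3$ or $D_4T_2$.

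Suppose that $\bb X_1$ has type $A_2^3$. The centre of its preimage in $\bb X_{\rm sc}$ has order $9$ and is generated by $Z(\bb X_{\rm sc})$ and a lift of $z$. So $F$ acts unipotently on this centre. The three factors are therefore linear, which is impossible.

Hence $\bb X_1=\bb D\bb T_2$ is a Levi subgroup, with $\bb D$ of type $D_4$ and $\bb T_2$ its connected centre. The component group of $Z(\bb X_1)$ is a $3$-group, so $Z(\bb D)\leq\bb T_2$. If $Q$ centralises $\bb D$, then $\bb J=\bb D$, and the $3'$-group $Z(\bb D)$ lies in $C^\circ_{\bb T_2}(Q)$. This is (ii).

Otherwise $\bb J$ is a factor of a proper subgroup $C^\circ_{\bb D}(Q)$ of $\bb D$. It has rank at least $2$, because factors of type $A_1$ are linear for $p=3$. There are at most two such factors, and neither has type $D_4$. As $R$ has odd order, (i) holds.

For the last assertion, write $R=Q\langle x\rangle$. The hypothesis on the centre shows that $x$ acts on $\widetilde{\bb J}$ as some $p$-element $u\in\widetilde{\bb J}^F$. Then $u$ is central in $C^\circ_{\bb X}(R)$. So $u\in C_R(Q)\leq Q$, and $u$ centralises $\bb J$.
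\end{proof}

\begin{prop}\label{three}
If $p=3$ and $\bb G$ is as in (I), with $\bb G_0$ of type $D_4$ or $E_n$, then $\F$ is realisable.
\end{prop}

\begin{proof}
We may assume that $P$ is non-abelian. Put $\bb K=\bb K_P$, $X=C_{\bb Y^F}(\bb K)$ and $M=N_{\bb Y^F}(\bb K)$. Then $P\leq X\unlhd M$. Let $Q$ be centric.

\emph{Step 1: the groups $\bb K_Q$.} Join $Q$ to $P$ by a chain with steps of index $3$, and apply Lemmas \ref{centric} and \ref{inner} with $\bb X=\bb Y$. At each step every simple factor is centralised, except that a factor of type $D_4$ may be replaced by the connected centraliser of a triality. There is at most one factor of type $D_4$, because the centraliser of $D_4D_4$ in $E_8$ is a $2$-group. So either $\bb K_Q=\bb K$, or
\begin{equation}\label{tri}
\bb K_Q=\bb D\bb K',\qquad\bb K=C^\circ_{\bb D}(x)\bb K'.
\end{equation}
Here $\bb D$ has type $D_4$, $Z(\bb D)\leq Z^\circ(\bb Y_Q)$, and $x\in P$ induces on $\bb D$ a non-inner automorphism of order $3$.

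No factor of $\bb K$ has type $E_m$. Otherwise $P/(P\cap Z(\bb G))$ would lie in the $F$-fixed points of a group of rank at most $1$, or of the centraliser $\mathrm{SL}_3$ of $E_6$ in $E_8$. In the latter case, $F$ acts non-trivially on $Z(\mathrm{SL}_3)=Z(E_6)$ by Lemma \ref{centric}(c). So the quotient would be cyclic in either case, and $P$ would be abelian. Thus all factors of $\bb K_Q$ have type $A$, $D$ or $G_2$.

\emph{Step 2: $\F\subseteq\F_P(M)$.} By Proposition \ref{sub}, it suffices to show that each $n\in N_{\bb Y^F}(Q)$ lies in $\bb Y_Q^FM$. This is clear if $\bb K_Q=\bb K$, so assume \eqref{tri}.

An outer coset of order $3$ in $\aut(\bb D)$ contains two $\bb D_{\rm ad}$-classes of elements of order $3$. Their centralisers are connected, of types $G_2$ and $A_2$ \cite[\S4.7]{gls}. By Lang's theorem, the automorphism induced by ${}^nx$ is therefore $\bb D_{\rm ad}^F$-conjugate to the one induced by $x^{\pm1}$. The map $\bb Y_Q\to\bb D_{\rm ad}$ has connected kernel, so it is surjective on $F$-fixed points. Hence some element of $\bb Y_Q^Fn$ normalises $C^\circ_{\bb D}(x)$. This element also normalises $\bb K'$, so it lies in $M$.

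\emph{Step 3: $N_X(Q)$ fixes $e_Q^\circ$.} Each of the groups $D_4(q)$, ${}^3D_4(q)$ and $G_2(q)$ has only one unipotent character of $3$-defect zero, by the lists of degrees in \cite[\S\S13.8--13.9]{carter}. An element $n\in N_X(Q)$ centralises $\bb K$, so it fixes $\psi_Q$, also in case \eqref{tri}.

The multiplicity of $\chi_Q$ in $R_{\bb T}^{\bb C_Q}(\theta_y)$ equals, up to a fixed sign, that of $\psi_Q$ in $R_{\bb T}^{\bb Y_Q}(1)$. Since $n$ fixes $y$, the characters $\chi_Q$ and ${}^n\chi_Q$ therefore have the same multiplicities. Unipotent characters of classical groups are determined by these multiplicities \cite[\S4.5]{gm}. For the other factors we use the uniqueness just noted. Hence ${}^n\chi_Q=\chi_Q$.

\emph{Step 4: conclusion.} The block $e_P$ has defect group $Z(P)$, so the stabiliser of $e_P^\circ$ in $C_G(P)$ is $Z(P)\bb C_P^F$. By Step 3,
\[C_X(P)=Z(P)(X\cap\bb C_P)=Z(P)Z(\bb Y_P)^F.\]
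By Lemma \ref{centric}(a), $Z(P)$ is a Sylow subgroup of $C_X(P)$. Also $N_X(P)$ fixes $e_P$, so $P$ is a Sylow subgroup of $X$.

By Step 2, the $\F_P(X)$-centric subgroups are $\F$-centric. So Step 3 gives $\F_P(X)\subseteq\F$. By Step 2 again, this subsystem is $\F$-invariant. It is defined on $P$, so it is normal and contains all components. Theorem \ref{facts}(a) now applies.
\end{proof}

\section{Proof of the main theorems}\label{s5}
By Proposition \ref{gen}, it remains to prove Theorem \ref{A}. Suppose that it fails, and take $H$, $B$, $N$, $c$, $\F$ and $\E$ as in Theorem \ref{red}, with $H=N$ if $p\leq3$. From now on, $(P,e_P)$ is a maximal $c$-Brauer pair and $\overline N=N/Z(N)$.

The system $\E$ has an exotic component. So $P$ is non-abelian, and by Theorem \ref{facts}(b),(e),
\begin{equation}\label{big}
|P|\geq2^{10}\ \text{ if }p=2,\qquad |P|\geq p^4\ \text{ if $p$ is odd}.
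\end{equation}

\subsection{Alternating groups, defining characteristic and sporadic groups}
For the groups in this subsection, $\F_P(N)$ has no exotic component when $P$ is a Sylow subgroup, by Theorem \ref{facts}(b). So the conclusion $\E=\F_P(N)$ of Lemma \ref{charp} gives a contradiction.

If $\overline N$ has Lie type in characteristic $p$, then Lemma \ref{charp} applies by the Borel--Tits theorem.

Let $\overline N=A_n$. If $p=2$, then $N=A_n$. The blocks of $S_n$ have realisable fusion systems \cite{pu}, so Lemma \ref{cliff}(d) and Theorem \ref{facts}(b) give a contradiction. If $p$ is odd, then a centric subgroup $Q$ has no fixed point, by Lemma \ref{fix}. So $C_{S_n}(Q)$ is a product of wreath products $U\wr S_m$ with each $U$ a non-trivial $p$-group. This group has characteristic $p$, and Lemma \ref{charp} applies.

We now treat the sporadic groups, for which compare \cite[\S9.4]{cr}, together with the exceptional covers of groups of Lie type. By \eqref{big} and \cite[Table 6.1.3]{gls}, the only exceptional covers left are those of $Sp_6(2)$, $O_8^+(2)$, $U_6(2)$, $F_4(2)$ and ${}^2E_6(2)$, with $p=3$.

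Three cases are immediate. The group $O'N$ has abelian Sylow $3$-subgroups. For $Co_3$ with $p=2$, the group $P$ is a self-centralising Sylow subgroup and $Z(N)=1$, so $c$ is principal. For $Co_1$ with $p=5$, the group $P$ is a Sylow subgroup whose centre has centraliser $5^{1+2}{:}SL_2(5)$, so Lemma \ref{charp} applies.

All other groups allowed by \eqref{big} appear in Table \ref{tab}, which also contains $HS$ and $A_9$ for use in the induction. For each group $L$, the table lists the centralisers of elements of order $p$ which do not have characteristic $p$, from \cite{atlas} and \cite[Table 5.3]{gls}. In each $L$, the centre of a Sylow $p$-subgroup contains an element whose centraliser has characteristic $p$.

\begin{table}[ht]\small
\begin{tabular}{c|l|l|r}
$p$&$L$&centralisers&$\delta(L)$\\\hline
2&$M_{24},Co_2,Th,J_4$&none&1\\
&$HS$&$2\times\aut(A_6)$&32\\
&$HN$&$2.HS.2$&128\\
&$He$&$2^2.L_3(4).2$&8\\
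&$Suz$&$(2^2\times L_3(4)).2$&8\\
&$Ru$&$2^2\times Sz(8)$&4\\
&$Co_1$&$(2^2\times G_2(4)).2$&8\\
&$Fi_{22}$&$2.U_6(2)$&2\\
&$Fi_{23}$&$2.Fi_{22}$, $2^2.U_6(2).2$&8\\
&$Fi_{24}'$&$2.Fi_{22}.2$&8\\
&$\mathbb B$&$2.{}^2E_6(2).2$, $(2^2\times F_4(2)).2$&8\\
&$\mathbb M$&$2.\mathbb B$&16\\\hline
3&$McL$&none&1\\
&$A_9,J_3$&$3\times A_6$&3\\
&$Sp_6(2)$&$3\times S_6$&3\\
&$O_8^+(2),U_6(2)$&$3\times U_4(2)$&3\\
&$F_4(2)$&$3\times Sp_6(2)$&9\\
&${}^2E_6(2)$&$3\times U_6(2)$, $3\times O_8^+(2).3$&27\\
&$Ly$&$3.McL$&3\\
&$Suz$&$3.U_4(3)$, $3^2\times A_6$&9\\
&$Co_3$&$3\times L_2(8).3$&9\\
&$Co_2$&$3\times U_4(2).2$&3\\
&$Co_1$&$3.Suz$, $3^2.U_4(3).2$, $3\times A_9$&27\\
&$Fi_{22}$&$3\times U_4(3).2$&3\\
&$Fi_{23}$&$3\times O_7(3)$&3\\
&$Fi_{24}'$&$3\times O_8^+(3).3$, $3^2\times G_2(3)$&9\\
&$Th$&$3\times G_2(3)$&3\\
&$HN$&$3\times A_9$&9\\
&$\mathbb B$&$3\times Fi_{22}.2$&9\\
&$\mathbb M$&$3.Fi_{24}'$, $3\times Th$&27\\\hline
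5&$Ly$&none&1\\
&$HN$&$5\times U_3(5)$&5\\
&$\mathbb B$&$5\times HS.2$&125\\
&$\mathbb M$&$5\times HN$&25\\\hline
7&$\mathbb M$&$7\times He$&343
\end{tabular}
\caption{Centralisers not of characteristic $p$}\label{tab}
\end{table}

\begin{lemma}\label{spor}
Let $L$ be in Table \ref{tab}, and let $R$ be a defect group of a block of a central $p'$-extension of $L$. Then $R$ is a Sylow subgroup, or $|R|\leq\delta(L)$.
\end{lemma}

\begin{proof}
We may assume that $R\neq1$. Let $z\in Z(R)$ have order $p$, and put $C=C_L(z)$. Then $R$ is a defect group of a block of the preimage of $C$. By Lemma \ref{charp}, we may assume that $C$ is listed. So $F^*(C)=O_p(C)K$ with $K$ quasisimple. Put $\overline K=K/Z(K)$. The image of $R\cap K$ in $\overline K$ is a defect group for a central $p'$-extension of $\overline K$.

Suppose that $R\cap K$ is a Sylow subgroup of $K$. If $C/F^*(C)$ is a $p'$-group, then $R$ is a Sylow subgroup of $C$. So $Z(R)$ contains the centre of a Sylow subgroup of $L$, and Lemma \ref{charp} applies. In the other listed cases, $C/F^*(C)$ is a $p$-group and the Sylow $p$-subgroups of $\overline K$ are self-centralising. Then $C_L(R)$ is a $p$-group, and Lemma \ref{charp} applies again.

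Otherwise $|R|\leq\delta(\overline K)\,|C|_p/|\overline K|_p$, where $\delta(\overline K)$ bounds the orders of the non-Sylow defect groups for $\overline K$. We may take $\delta(\overline K)=1$ if $\overline K$ has Lie type in characteristic $p$. For $p=3$ this includes $A_6$, $U_4(2)$ and $L_2(8)$. We take $\delta(\overline K)=|\overline K|_p/p$ for $(\overline K,p)=(A_6,2)$, $(HS,5)$ and $(He,7)$. Every other $\overline K$ occurs earlier in the table, and the last column follows by induction.
\end{proof}

By \eqref{big} and Lemma \ref{spor}, $P$ is a Sylow subgroup of $N$. So Lemma \ref{charp} applies, and all these groups are excluded.

\subsection{Groups of Lie type in non-defining characteristic}\label{lie}
By \eqref{big}, $\overline N$ is not the Tits group. So $N$ is a central quotient of $G_0=\bb G_0^F$, where $\bb G_0$ is simple and simply connected in characteristic $r\neq p$. We lift $c$ to $G_0$. This changes $\E$ at most by a central extension. When $\bb G$ is as in (I), (II) or (III), let $b$ be a block of $G=\bb G^F$ covering $c$, and put $\G=\F(G,b)$. By Lemma \ref{cliff}(d), $\G$ has an exotic component.

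\emph{The prime $2$.} The Sylow $2$-subgroups of $G_2(q)$ and ${}^2G_2(q)$ have sectional rank at most $4$. All other types are excluded by Proposition \ref{two} and Theorem \ref{facts}(b).

From now on $p$ is odd. The groups ${}^2B_2$ and ${}^2G_2$ have abelian Sylow $p$-subgroups, and for $p\geq5$ so do $G_2$, ${}^3D_4$, $F_4$ and ${}^2F_4$.

\emph{Types $E_n$ with $p\geq5$.} For centric $Q$, let $\bb J_Q$ be the product of the non-linear factors of $C^\circ_{\bb G_0}(Q)$. By Lemma \ref{inner}, $\bb J_Q=\bb J_P$. So $N_H(Q)$ normalises the image of $\bb J_P^F$ in $N$, and Theorem \ref{red}(c) gives $\bb J_P=1$.

Since $p\nmid|Z(G_0)|$, the centric subgroups of $\G$ are the products of those of $\E$ with $Z(\bb G)^F_p$. So Theorem \ref{principal}(b) shows that $\G$ is the $p$-fusion system of $\bb Y^F$. The simple factors of $\bb Y$ have rank at most $8$, contradicting Theorem \ref{facts}(b).

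\emph{Exceptional types with $p=3$.} Proposition \ref{three} excludes $E_n$ and ${}^3D_4$.

In $G_2(q)$ and ${}^2F_4(q)$, an element of order $3$ has centraliser of the form $\mathrm{SL}_3(\varepsilon q)$ or $\mathrm{GL}_2(\varepsilon q)$, with $3\mid q-\varepsilon$. The latter group has abelian Sylow $3$-subgroups, and the non-principal $3$-blocks of the former have abelian defect groups. Applying this to an element of $Z(P)$ shows, by Brauer's Third Main Theorem, that $c$ is principal. This is a contradiction.

Let $N=F_4(q)$, and let $s$ be the semisimple $3'$-label of $c$. If the centraliser of $s$ lies in a proper Levi subgroup, then $\E$ is the fusion system of a block of a proper subgroup of $N$ \cite[Theorem 7.7]{bdr}, contrary to minimality. The non-principal unipotent $3$-blocks have abelian defect groups \cite{en}. So $s\neq1$ is isolated.

By \cite[Theorem 1.2 and \S3]{km}, non-abelian defect groups then occur only as follows. There is a torus $\bb T$ with $|\bb T^F|=(q-\varepsilon)^4$, where $3\mid q-\varepsilon$. The group $A=\bb T^F_3$ has index $3$ in $P$, and $e_A$ is the block of a $3'$-character $\theta$ of $\bb T^F$. The automiser $W_1=\aut_\E(A)$ is a reflection subgroup of $W(F_4)$ of type $B_4$, $B_3A_1$ or $A_3A_1$.

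Write $3^a=(q-\varepsilon)_3$. Over $\mathbb Z_3$, the group $P/A$ acts on $\Lambda(\bb T)$ by permuting three vectors of a basis cyclically. So $Z(P)\cong C_{3^a}^2$, and $\bb L=C_{\bb G_0}(Z(P))$ is a Levi subgroup of type $A_2$, with $P$ a Sylow subgroup of $\bb L^F$. Since $\theta$ is $P$-stable, it extends to a linear $3'$-character of $\bb L^F$. So $e_{Z(P)}$ is a twist of the principal block by a linear character, and $C_\E(Z(P))=\F_P(\bb L^F)$.

Let $\mathcal S$ be the $3$-fusion system of $N$, on a Sylow subgroup normalising $A$ and containing $P$. Thus $C_{\mathcal S}(Z(P))=\F_P(\bb L^F)$. We claim that $\E$ is the only saturated subsystem of $\mathcal S$ on $P$ which contains $C_{\mathcal S}(Z(P))$ and induces $W_1$ on $A$.

Let $Q\neq A$ be essential in such a subsystem. Suppose that $Q$ is abelian. Then $Q=Z(P)\langle x\rangle$ with $x\in P\setminus A$, and $x$ is regular in $\bb L$. So $Q$ is the Sylow $3$-subgroup of a maximal torus of $\bb L^F$. It has order $3^{2a+1}$ and its centraliser is a torus, so this is a Coxeter torus and $Q\cong C_{3^{a+1}}\times C_{3^a}$. Then $\aut(Q)$ has a normal Sylow $3$-subgroup, which is impossible for an essential subgroup.

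So $Q$ is non-abelian and $Z(Q)=Z(P)$. Hence $O^{3'}$ of the automiser of $Q$ centralises $Z(P)$. By saturation, the automiser of $P$ consists of those $\mathcal S$-automorphisms whose restriction to $A$ lies in $W_1$. The claim follows from Alperin's Fusion Theorem.

By \cite[Theorem A]{bmo}, $\mathcal S$ is isomorphic to the $3$-fusion system of $F_4(q')$, where $q'=4^{3^{a-1}}$. The isomorphism takes $A$, the unique abelian subgroup of largest order, to the $3$-part of a split torus. It takes $W_1$ to a reflection subgroup. In characteristic $2$, every reflection subgroup of $W(F_4)$ is the Weyl group of a connected reductive subgroup containing this torus. The $3$-fusion system of the corresponding subgroup of $F_4(q')$ has the two properties in the claim. So $\E$ is realisable, a contradiction.

\emph{Classical types.} Suppose first that $G_0=\mathrm{SL}_n(\varepsilon q)$ with $p\mid q-\varepsilon$. Then every $\bb C_Q$ has only linear factors.

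In the other cases, Lemma \ref{fix} gives $C_V(Q)=0$ for all centric $Q$. This excludes type $B_n$ with $q$ odd, since $[V,Q]$ has even dimension. For even $q$ we regard $B_n$ as $C_n$. The centraliser of $Q$ in the classical group is then a product of groups $\mathrm{GL}_{n_i}(\varepsilon_iq^{m_i})$ with $p\mid q^{m_i}-\varepsilon_i$, see \cite{br,fs}.

So in every case Theorem \ref{principal}(b) applies, with $\bb G$ as in (I) or (III). Thus $\G$ is the $p$-fusion system of $\bb Y^F$. Theorem \ref{facts}(b) now gives a contradiction, unless $p\geq5$ and $p\nmid q^2-1$.

\subsection{The remaining classical groups}
We now have $p\geq5$ and $p\nmid q^2-1$. Both $H/N$ and $G/G_0$ are $p'$-groups. So $\F$, $\E$ and $\G=\F_P(\bb Y^F)$ are all defined on $P$, and by Lemma \ref{cliff}(b) they have the same $O^{p'}$. Let $f_Q$ and $\tilde e_Q$ denote the blocks in the Brauer pairs for $B$ and $b$. We choose them to cover $e_Q$. We will show that $\F$ contains a realisable subnormal subsystem on $P$.

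Up to $p'$-tori and $p'$-isogenies, $\bb Y^F$ is a product of general linear, unitary, symplectic and even-dimensional special orthogonal groups. Since $C_V(P)=0$, the description in \cite[\S4]{or} gives a decomposition $\G=\prod_i\G_i$ of the following form. The system $\G_i$ is defined on a Sylow subgroup of $C_{p^{a_i}}\wr S_{w_i}$, with base group $A_i$. The automiser of $A_i$ is the monomial reflection group $G(m_i,1,w_i)$, or $G(m_i,2,w_i)$ for an orthogonal factor, where $m_i\mid p-1$.

The group $A=\prod_iA_i$ is centric and characteristic in $P$. Its centraliser $\bb L=C_{\bb G}(A)$ is a Levi subgroup, and $\bb T=\bb Y_A$ is a maximal torus with $\bb T^F_p=A$. Put $L=\bb L^F$ and $L_0=L\cap G_0$. The block $\tilde e_A=\gamma_A(y)$ has canonical character $\pm R^{\bb L}_{\bb T}(\theta_y)$.

Let $t\in N_{\bb Y^F}(A)$ induce one of the generating reflections of $\aut_\G(A)$. Since $G=G_0\bb T^F$, we may take $t\in G_0$. Put $A_0=C_A(t)$. Then $A/A_0$ is cyclic, and the pointwise stabiliser of $A_0$ in $\aut_\G(A)$ is a $p'$-group. Let $\bb M$ be the Levi subgroup $C_{\bb G}(A_0)$, and put $M=\bb M^F$. Then $(A,\tilde e_A)$ is a maximal Brauer pair for the block $\tilde e_{A_0}$ of $M$, and $A$ is a Sylow subgroup of $C_M(y)$.

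\begin{lemma}\label{generic}
For each Gelfand--Graev character $\Gamma$ of $M$, there is a unique irreducible Brauer character $\varphi_\Gamma$ which is a constituent of the reduction of $\pm R^{\bb M}_{\bb T}(\theta_y)$ and satisfies $\langle\Gamma,\varphi_\Gamma\rangle\neq0$. It belongs to $\tilde e_{A_0}$.
\end{lemma}

\begin{proof}
Let $\eta$ be a faithful character of $A/A_0$. The stabiliser of $\theta_y$ in $N_M(\bb T)/\bb T^F$ is a $p'$-group acting faithfully on $A/A_0$. So $\theta_y\eta$ is in general position, and $\chi=\pm R^{\bb M}_{\bb T}(\theta_y\eta)$ is irreducible. It has the same reduction as $\pm R^{\bb M}_{\bb T}(\theta_y)$, and $|M|_p/\chi(1)_p=|A|$.

By Proposition \ref{sub} for $\bb M$, the block of $\chi$ has a maximal pair $(R,e)$ with $R\leq C_M(y)$ and $e\gamma_R(y)\neq0$. Since $|R|\geq|A|$, we may take $R=A$, and then $e=\tilde e_A$. So $\chi$ belongs to $\tilde e_{A_0}$.

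Finally, $\Gamma$ is projective, and $\langle\Gamma,\chi\rangle=1$ because $\chi$ is an irreducible Deligne--Lusztig character. This gives the existence and uniqueness of $\varphi_\Gamma$.
\end{proof}

\begin{prop}\label{rigid}
In case (I), $t$ fixes $e_A$ and $f_A$. In case (III), $t^2$ fixes $f_A$, and so does $t$ if $C_V(A_0)=0$.
\end{prop}

\begin{proof}
Consider case (I). Let $\sigma$ be an automorphism of $G_0$ which centralises $A$ and fixes $e_A$. Extend it to a bijective endomorphism of $\bb G$ commuting with $F$. Let $U\leq k^\times$ be a finite group containing the values of all linear characters of $G/G_0$. For such a character $\mu$, define an automorphism $\delta$ of $G\times U$ by
\[\delta(g,u)=(\sigma(g),\mu(g)u).\]
Let $W$ be the simple module of $\tilde e_A$, with $U$ acting by scalars. As $L/L_0\cong G/G_0$ is abelian and $\sigma$ fixes $e_A$, there is a $\mu$ for which $\delta$ fixes $W$. Take any such $\mu$.

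Then $\delta$ fixes $R^{\bb L}_{\bb T}(\theta_y)$, hence the $L$-class of $(\bb T,\theta_y)$, and hence $R^{\bb M}_{\bb T}(\theta_y)$. Since $Z(\bb M)$ is connected, $M$ has only one Gelfand--Graev character $\Gamma$. So $\delta$ fixes $\Gamma$, and by Lemma \ref{generic} it fixes $\varphi_\Gamma$. Lemma \ref{cyclic}, applied to $M\times U$, gives $\zeta(t,\delta)=1$. As $\mu(t)=1$, equation \eqref{zeta} becomes
\begin{equation}\label{comm}
\delta_Wt_W\delta_W^{-1}t_W^{-1}=(\sigma(t)t^{-1})_W .
\end{equation}

First take $\sigma=1$. The operators $\delta_W$, for the various $\mu$, span $\mathrm{End}_{L_0}(W)$: they span the eigenspaces of the abelian $p'$-group $L/L_0$ on it. So $t_W$ commutes with this algebra and preserves every simple $L_0$-submodule of $W$. One such submodule, $W_0$ say, is the simple module of $e_A$. Hence $t$ fixes $e_A$.

For general $\sigma$, we can multiply $\delta_W$ by a unit of $\mathrm{End}_{L_0}(W)$ so that it preserves $W_0$. This does not affect \eqref{comm}. Restricting \eqref{comm} to $W_0$ gives $\zeta(t,\sigma)=1$ for the pair $(A,e_A)$ of $G_0$. This holds for every $\sigma$ induced by $C_H(A,e_A)$. So $t$ fixes $f_A$, by Section \ref{pair}.

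In case (III) we have $G=G_0$ and $\tilde e_A=e_A$, and no $\mu$ is needed. The group $M$ has at most two Gelfand--Graev characters, so $\sigma^2$ fixes one of them. Lemmas \ref{generic} and \ref{cyclic} give $\zeta(t^2,\sigma)=\zeta(t,\sigma^2)=1$. If $C_V(A_0)=0$, then $\bb M$ is a product of general linear groups. It then has only one Gelfand--Graev character, and $\zeta(t,\sigma)=1$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
In case (I), put $\G_0=\G$. By Proposition \ref{rigid}, $\aut_\G(A)$ lies in both $\aut_\E(A)$ and $\aut_\F(A)$. So $\G_0$ lies in $\E$ and in $\F$. The group $N_{G_0}(A,e_A)$ permutes the blocks of $L$ covering $e_A$, and this action commutes with the transitive action of the linear characters of $L/L_0$. So the stabiliser of $\tilde e_A$ is normal, and $\G_0\unlhd\E$.

In case (III), we have $\G=\E$, and $\bb Y$ has no orthogonal factors. Let $\G_0\unlhd\G$ be the product of the subsystems of the $\G_i$ with automisers $G(m_i,\gcd(2,m_i),w_i)$. These groups are generated by the non-diagonal reflections, for which $C_V(A_0)=0$, and the squares of the diagonal ones. So $\G_0\subseteq\F$ by Proposition \ref{rigid}. Each factor of $\G_0$ is either $\G_i$ or the $p$-fusion system of an even-dimensional special orthogonal group, see \cite{ru} and \cite[\S4]{or}.

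In both cases, $\G_0$ is realisable and $\G_0\unlhd\E\unlhd\F(H,N,c)$. The systems $\G_0$, $\E$ and $\F$ have index prime to $p$ in $\F(H,N,c)$, so they correspond to subgroups of one finite group. Since $\G_0\subseteq\F$, it follows that $\G_0$ is subnormal in $\F$. It contains all components of $\F$, so $\F$ is realisable by Theorem \ref{facts}(a). This final contradiction proves Theorem \ref{A}, and Theorem \ref{B} follows from Proposition \ref{gen}.
\end{proof}

\subsection{Remark}
We compare the argument with the earlier ones. For unipotent blocks, Cabanes \cite{ca} obtains a realising group as a control subgroup, and Serwene \cite{s2} obtains one from a generalised Fong reduction. Both start from the $e$-cuspidal pair of the block. Here we use the parametrisation of non-unipotent blocks only for $F_4$ with $p=3$, and elsewhere the element $y$ takes its place. For general linear and unitary groups, Theorem \ref{principal} is in substance due to Brou\'e \cite{br}. The price of this generality is that the realising group is usually not explicit, since Theorem \ref{facts}(a) only asserts that it exists.

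\end{document}
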